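\documentclass[10pt,conference]{IEEEtran}

\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ox}{\otimes}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cT}{{\cal T}}
\newcommand{\KBB}{K_{\rm BB84}}

\begin{document}

\title{The one-way key rate of BB84 at low noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the key rate of BB84 with one-way classical post-processing
for every quantum bit error rate $q\le 7.5\%$, and that of the six-state
protocol for $q\le 8.8\%$. In these ranges no processing of blocks does
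better than adding independent noise to each raw bit. Our main tool is an
entropy inequality that replaces quantum side information about a bit by
classical side information. The BB84 rate is $1-2H(q)+\gamma(q)$, where
$\gamma(q)$ is an explicit one-variable maximum that is exponentially small
in $1/q$. At every error rate, it is at most $1-2H(q)+2\gamma(q)$.
\end{abstract}

\section{Introduction}

The basic figure of merit of a key distribution protocol is the number of
secret bits it yields per signal. When the eavesdropper's data are
classical and public discussion runs one way, this number is given by an
optimization over a single signal \cite{CK78,AC93}. When she holds a
quantum system, the known formula involves arbitrarily many signals, and
one signal is not always enough \cite{SRS08,TBR20}. As far as we know, the
one-way rate of BB84 \cite{BB84} has not been determined at any error rate
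between $0$ and the no-cloning point $14.6\%$.

To state the problem, let Eve apply the Pauli error $X^uZ^v$ with
probability $p_{uv}>0$ and keep the environment. Write
\begin{equation}
p_u=p_{u0}+p_{u1},\quad q=p_1<\tfrac12,\quad f_u=p_{u1}/p_u .
\end{equation}
Alice's raw bit $A$ is uniform. Bob's bit is $B=B_q$, where $B_q$ denotes
$A$ flipped with probability $q$. Eve's system $E$ consists of the label
$u$ and a qubit $E_{f_u}$, where $E_f$ denotes a qubit in the state
\begin{equation}
\ket{e^f_A}=\sqrt{1-f}\,\ket0+(-1)^A\sqrt f\,\ket1 .
\end{equation}
For independent copies of any state with classical $A$, the one-way key
rate is \cite{DW05}
\begin{equation}\label{Eq:DW}
K=\lim_{n\to\infty}\frac1n\max\left[I(U;B^n|V)-I(U;E^n|V)\right],
\end{equation}
where the maximum is over classical processings $A^n\to U\to V$. We write
$K(\bp)$ for this rate under the Pauli attack $\bp=(p_{uv})$. We write
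$\KBB(q)$ and $K_6(q)$ for the best one-way rates per sifted bit of BB84
and the six-state protocol \cite{Bruss98} that are secure against all
attacks with error rate $q$ in each basis. Entropies are in bits unless
stated otherwise, and $H(q)$ is the binary entropy.

Shor and Preskill \cite{SP00} achieved the rate $1-2H(q)$. Renner, Gisin
and Kraus \cite{RGK05} raised it by letting Alice flip each bit with
probability $t$. Their rate is $1-2H(q)+\gamma(q)$, where
\begin{align}
\gamma(q)=\max_{0\le t\le1}\Big[&
H\Big(\tfrac12-\tfrac12\sqrt{1-16q(1-q)t(1-t)}\Big)\nonumber\\
&-H(q+t-2qt)+H(q)\Big].\label{Eq:gamma}
\end{align}
In the other direction, Smith and Smolin \cite{SS08} proved
\begin{equation}\label{Eq:SS}
\KBB(q)\le H\big(\tfrac12-2q(1-q)\big)-H\big(2q(1-q)\big).
\end{equation}
Later work \cite{SSWR17,LLS18,Wang21,KFG22} tightened this, but left a gap
that is polynomial in $q$ as $q\to0$. Here we close the gap, showing that
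\begin{equation}
\KBB(q)=1-2H(q)+\gamma(q)\qquad(0<q\le0.075).
\end{equation}

We begin by defining the classical equivalent of a quantum side channel,
and use it to bound $K(\bp)$ for every Pauli attack. After reviewing the
known bounds, we find $K(\bp)$ exactly at low noise and evaluate the result
for both protocols. We end by showing that no degradable extension can give
these rates.

\section{Classical Equivalents}

A joint state of a bit $A$ and a finite-dimensional system $R$ is a pair of
matrices $M,N\ge0$ with $\Tr(M+N)=1$, one for each value of $A$. We put
$S(M)=-\Tr M\log M$ whether or not $M$ is normalized.

\begin{definition}
Let $e_0,e_1$ be pure states with $\Tr e_0e_1=x$. For $M,N\ge0$, define
\begin{equation}\nonumber
\Phi_x(M,N)=S(M)+S(N)-S(M\ox e_0+N\ox e_1).
\end{equation}
\end{definition}

This function is homogeneous of degree one in $(M,N)$, and
\begin{align}
H(A|E_fR)&=\Phi_{(1-2f)^2}(M,N),\label{Eq:HE}\\
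H(A|B_qR)&=\Phi_1((1-q)M,qN)\nonumber\\
&\quad+\Phi_1(qM,(1-q)N).\label{Eq:HB}
\end{align}
For classical $R$, these are averages over the posterior probability $t$
that $A=1$. We ask for the same in the quantum case, but only at $x=1$.

\begin{definition}
A probability measure $\nu$ on $[0,1]$ is a {\em classical equivalent} of
$(M,N)$ if, for all $\alpha,\beta>0$,
\begin{equation}\label{Eq:Equiv}
\Phi_1(\alpha M,\beta N)=\int\Phi_1(\alpha(1-t),\beta t)\,d\nu(t).
\end{equation}
\end{definition}

Bob's advantage over Eve, given $R$, is
\begin{align}
\Delta_{q,f}(A|R)&=H(A|E_fR)-H(A|B_qR),\\
\Delta(A|R)&=\sum_up_u\Delta_{q,f_u}(A|R).
\end{align}
When $R$ is trivial and $\Pr(A=1)=t$, $\Delta_{q,f}$ equals
\begin{equation}\nonumber
\delta_{q,f}(t)=H(q+t-2qt)-H(q)-\psi\big(4f(1-f)t(1-t)\big),
\end{equation}
where $\psi(w)=H(\frac12-\frac12\sqrt{1-4w})$ is the entropy of a qubit
state with determinant $w$. Let $K_0=1-H(\bp)$ be the hashing rate, and put
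\begin{align}
\gamma&=\max_t\Big[-\sum_up_u\delta_{q,f_u}(t)\Big],\\
\gamma'&=\max_t\Big[-\sum_up_u\delta_{f_u,q}(t)\Big].
\end{align}
The following theorem is our main tool. Its proof comes after three lemmas.

\begin{theorem}\label{Thm:Main}
Every joint state of a bit $A$ and a system $R$ satisfies
\begin{equation}\label{Eq:DeltaRange}
-\gamma\le\Delta(A|R)\le K_0+\gamma'.
\end{equation}
Consequently, for every Pauli attack,
\begin{equation}\label{Eq:Sandwich}
K_0+\gamma\le K(\bp)\le K_0+\gamma+\gamma'.
\end{equation}
\end{theorem}

The first lemma is a consequence of Frenkel's integral formula
\cite{Frenkel23} (see also \cite{HT24}). For $\rho,\sigma\ge0$ with
${\rm supp}\,\rho\subseteq{\rm supp}\,\sigma$, the formula reads
\begin{align}
&\Tr\rho(\ln\rho-\ln\sigma)=\Tr(\rho-\sigma)\nonumber\\
&\quad+\int_1^\infty\Big[\frac{\Tr(\rho-s\sigma)_+}{s}
+\frac{\Tr(\sigma-s\rho)_+}{s^2}\Big]ds.\label{Eq:Frenkel}
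\end{align}
In the next two proofs, entropies are in nats.

\begin{lemma}\label{Lem:Exist}
Every state $(M,N)$ has a classical equivalent.
\end{lemma}
\begin{IEEEproof}
Let
\begin{equation}\nonumber
m(\alpha,\beta)=\min_{0\le T\le I}\Tr[\alpha MT+\beta N(I-T)].
\end{equation}
The function $k(\beta)=m(1,\beta)$ is concave and nondecreasing, and
$0\le k(\beta)\le\min(\Tr M,\beta\Tr N)$. Hence
$k(\beta)=\int\min(s,\beta)\,d\mu(s)$ for the positive measure $\mu=-k''$
on $(0,\infty)$, with $\int d\mu\le\Tr N$ and $\int s\,d\mu\le\Tr M$. Let
$\nu$ be the image of $(1+s)\,d\mu(s)$ under $t=1/(1+s)$. Its mass is at
most one, and we put any missing mass at $t=0$. Then
\begin{equation}\label{Eq:m}
m(\alpha,\beta)=\int\min(\alpha(1-t),\beta t)\,d\nu(t).
\end{equation}

Now apply (\ref{Eq:Frenkel}) with $\sigma=\alpha M+\beta N$, first to
$\rho=\alpha M$ and then to $\rho=\beta N$. Since
$\Tr(\beta N-\alpha M)_+=\beta\Tr N-m(\alpha,\beta)$, and likewise with the
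two matrices exchanged, adding the results gives
\begin{equation}\nonumber
\Phi_1(\alpha M,\beta N)=\int_0^\infty
\frac{m(s\alpha,\beta)+m(\alpha,s\beta)}{(1+s)^2}\,ds .
\end{equation}
The same identity holds for the scalars $(1-t,t)$. Substituting
(\ref{Eq:m}) and exchanging the integrals proves (\ref{Eq:Equiv}).
\end{IEEEproof}

A classical equivalent is exactly as useful as $R$ to someone who also
holds a classical signal. The next lemma, which is the main new step, says
that it is at least as useful to someone who holds a pure-state signal.
Information combining with quantum side information was studied in
\cite{HR18}.

\begin{lemma}\label{Lem:Compare}
Let $M,N>0$ have classical equivalent $\nu$. Then, for $0\le x\le1$,
\begin{equation}
\Phi_x(M,N)\ge\int\Phi_x(1-t,t)\,d\nu(t).
\end{equation}
\end{lemma}
\begin{IEEEproof}
We show that $F(x,\alpha,\beta)=\Phi_x(\alpha M,\beta N)$ obeys an elliptic
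differential inequality that is an equation for scalars, and then use the
maximum principle.

The nonzero spectrum of $\alpha M\ox e_0+\beta N\ox e_1$ is that of
\begin{equation}\nonumber
J=\begin{pmatrix}\alpha M&\sqrt{x\alpha\beta}\sqrt M\sqrt N\\
\sqrt{x\alpha\beta}\sqrt N\sqrt M&\beta N\end{pmatrix}.
\end{equation}
For $s>0$, put $P=\alpha M(s+\alpha M)^{-1}$, $Q=\beta N(s+\beta N)^{-1}$
and $C=P^{1/2}QP^{1/2}$, so that $0<C<I$. Taking a Schur complement,
\begin{equation}\nonumber
\det(s+J)=\det(s+\alpha M)\det(s+\beta N)\det(I-xC).
\end{equation}
As $L\to\infty$, the integral $\int_0^L\ln(s+a)\,ds$ equals $-a\ln a$ plus
an affine function of $a$, up to $o(1)$. The affine terms cancel because
$J$ and $\alpha M\oplus\beta N$ have the same size and trace. Therefore
\begin{equation}\nonumber
F=-\int_0^\infty\ln\det(I-xC)\,ds=\sum_{k\ge1}\frac{x^k}{k}\,\ell_k,
\end{equation}
where $\ell_k=\int_0^\infty\Tr(PQ)^k\,ds$. We have
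$\|P\|,\|Q\|\le\min(1,c/s)$, with $c$ locally uniform in $\alpha,\beta$.
This justifies the termwise operations below for $0<x<1$.

Note that
\begin{align}
\alpha\partial_\alpha P&=-s\partial_sP=P(I-P),\nonumber\\
\beta\partial_\beta Q&=-s\partial_sQ=Q(I-Q).\nonumber
\end{align}
Integrating by parts in $s$ gives
\begin{equation}\label{Eq:Parts}
\ell_k=k\int_0^\infty\Tr[(PQ)^k(2I-P-Q)]\,ds .
\end{equation}
Differentiating in $\alpha$ and then in $\beta$ gives
\begin{align}
&\frac{\alpha\beta}{k}\,\partial_\alpha\partial_\beta\ell_k\nonumber\\
&=\sum_{j=1}^k\int_0^\infty\Tr[(I-P)(PQ)^j(I-Q)(PQ)^{k-j}]\,ds\nonumber\\
&=(1-k)\ell_k+\sum_{j=1}^k\int_0^\infty\Tr[PC^jP^{-1}C^{k+1-j}]\,ds .\nonumber
\end{align}
In the last line we expanded $I-P$ and $I-Q$, and used (\ref{Eq:Parts})
together with $(PQ)^j=P^{1/2}C^jP^{-1/2}$ and $Q=P^{-1/2}CP^{-1/2}$. On the
other hand,
\begin{equation}\nonumber
x(1-x)F_{xx}=\sum_{k\ge1}x^k\left[(1-k)\ell_k+k\ell_{k+1}\right].
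\end{equation}
Subtracting, and writing $\Gamma=\sum_{j\ge1}x^jC^j$, we find
\begin{align}
&\alpha\beta F_{\alpha\beta}-x(1-x)F_{xx}\nonumber\\
&\quad=\frac1x\int_0^\infty
\left(\Tr[P\Gamma P^{-1}\Gamma]-\Tr\Gamma^2\right)ds\ge0.\label{Eq:PDE}
\end{align}
Indeed, in a basis where $P$ is diagonal with entries $\pi_i$, the
integrand is
$\frac12\sum_{i,j}|\Gamma_{ij}|^2(\pi_i/\pi_j+\pi_j/\pi_i-2)$. For scalars,
(\ref{Eq:PDE}) is an equality.

Now define
\begin{equation}\nonumber
w(x,y)=\Phi_x(e^yM,e^{-y}N)-\int\Phi_x(e^y(1-t),e^{-y}t)\,d\nu .
\end{equation}
The bounds on $P$ and $Q$ are uniform in $t$, so we may differentiate under
the integral. By homogeneity, (\ref{Eq:PDE}) becomes
\begin{equation}\label{Eq:w}
\tfrac14(w-w_{yy})-x(1-x)w_{xx}\ge0\qquad(0<x<1).
\end{equation}
The function $w$ is continuous on $[0,1]\times{\mathbb R}$. It vanishes at
$x=0$ because $\Phi_0=0$, and at $x=1$ by (\ref{Eq:Equiv}). Since
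conditioning reduces entropy, both of its terms lie between $0$ and
\begin{equation}\nonumber
\Phi_1(e^yM,e^{-y}N)\le\Phi_1(e^y\Tr M,e^{-y}\Tr N),
\end{equation}
which tends to $0$ as $|y|\to\infty$. So if $w$ took a negative value, it
would have a negative minimum in the interior. There $w_{xx},w_{yy}\ge0$,
contradicting (\ref{Eq:w}). Hence $w(x,0)\ge0$.
\end{IEEEproof}

The last lemma is a form of the duality between bit and phase information
\cite{Renes18}. We prove the version we need.

\begin{lemma}\label{Lem:Dual}
For every state of a bit $A$ and a system $R$, there is a state of a bit
$A'$ and a system $R'$ such that, for all $q$ and $f$,
\begin{equation}\nonumber
\Delta_{q,f}(A|R)+\Delta_{f,q}(A'|R')=1-H(q)-H(f).
\end{equation}
\end{lemma}
\begin{IEEEproof}
Write $M_0=M$ and $M_1=N$. Choose purifications $\ket{m_a}_{RR'}$ of $M_a$
that are supported on the $(-1)^a$ eigenspaces of a reflection $Z'$ on
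$R'$. Let $A'$ be uniform. Given $A'=j$, let $R'$ be in the marginal
$\omega_j$ of $\ket{m_0}+(-1)^j\ket{m_1}$, so that $\omega_1=Z'\omega_0Z'$.
Let $B'_f$ and $E'_q$ be the signals generated from $A'$.

The pure state $\sum_a\ket{m_a}\ket{e^f_a}$ has marginal
$(1-f)\omega_0+f\omega_1$ on $R'$, and its other marginal is the state of
$RE_f$. Hence $S(B'_fR')=1+S(E_fR)$.

The state of $R'E'_q$ is $\omega_0\ox\ket{e^q_0}\bra{e^q_0}$ dephased in
the eigenspaces of $Z'\ox Z$. Let $W(b|a)=\Pr(B_q=b|A=a)$. The block with
eigenvalue $(-1)^b$ is a marginal of
$\sum_a\sqrt{W(b|a)}\ket{m_a}\ket{a\oplus b}$, whose marginal on $R$ is
$\sum_aW(b|a)M_a$. Hence $S(E'_qR')=S(B_qR)$.

The claim follows on adding
\begin{equation}\nonumber
\Delta_{q,f}(A|R)=S(B_qR)-S(E_fR)-H(q)
\end{equation}
to the corresponding expression for $\Delta_{f,q}(A'|R')$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{Thm:Main}]
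Suppose $M,N>0$. By (\ref{Eq:HE}), (\ref{Eq:HB}) and Lemmas \ref{Lem:Exist}
and \ref{Lem:Compare}, a single measure $\nu$ satisfies
$\Delta_{q,f}(A|R)\ge\int\delta_{q,f}\,d\nu$ for all $q,f\in(0,1)$.
Averaging over $u$ gives
\begin{equation}\nonumber
\Delta(A|R)\ge-\gamma,\qquad\sum_up_u\Delta_{f_u,q}(A|R)\ge-\gamma'.
\end{equation}
Both inequalities extend to singular $M,N$ by continuity. Apply the second
to the state $A'R'$ of Lemma \ref{Lem:Dual}. Since
$H(\bp)=H(q)+\sum_up_uH(f_u)$, this gives the upper bound in
(\ref{Eq:DeltaRange}).

For classical $W$ generated from $A^n$, define
\begin{equation}\nonumber
G(W)=H(A^n|E^nW)-H(A^n|B^nW).
\end{equation}
The bracket in (\ref{Eq:DW}) is $G(V)-G(UV)$. Following \cite{CK78},
exchange $E_i$ for $B_i$ one signal at a time, with
$R_i=B_1\cdots B_{i-1}E_{i+1}\cdots E_n$. Given $A_i$, each of $B_i$ and
$E_i$ is independent of $R_iW$ and of Alice's other bits. The chain rule
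therefore gives
\begin{equation}\label{Eq:Chain}
G(W)=\sum_{i=1}^n\Delta(A_i|R_iW).
\end{equation}
Thus $G(V)\le n(K_0+\gamma')$ and
\begin{equation}\label{Eq:GLower}
G(UV)\ge-n\gamma,
\end{equation}
which proves the upper bound in (\ref{Eq:Sandwich}).

The lower bound is the rate of \cite{RGK05}. Take $n=1$, let $V$ be
trivial, and let $U$ be $A$ flipped with probability $t$. Then $G(V)=K_0$
and $G(UV)=\sum_up_u\delta_{q,f_u}(t)$, and we optimize over $t$.
\end{IEEEproof}

\section{Known upper bounds}

In this section we describe the earlier techniques, and show that the
no-cloning and convexity arguments can be combined with Theorem
\ref{Thm:Main}.

\subsection{Degradable extensions}

The rate $K(\bp)$ is at most the private capacity $C_p$ of the Pauli
channel, for which Alice may choose any quantum encoding. In turn, $C_p$ is
at most the maximal coherent information $Q^{(1)}(\cT)$ of any degradable
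channel $\cT$ whose output can be processed into Bob's \cite{S08,SS08}.
This gives (\ref{Eq:SS}), which exceeds $1-2H(q)$ by $2q+o(q)$. Approximate
degradability \cite{SSWR17} reduces the excess to $O(q^2\log(1/q))$
\cite{LLS18}, and nonorthogonal flags give further improvements
\cite{Wang21,KFG22}. Section \ref{Sec:Sym} gives a limit on what degradable
extensions can achieve.

\subsection{Optimality of hashing}

Mao and Fang \cite{MF26} and Bhalerao {\em et al.} \cite{BLL26} recently
proved that the quantum capacity of a low-noise channel is single-letter.
For depolarizing noise, \cite{BLL26} shows that it equals $K_0$ up to total
error probability $0.0444$, that is, $q\le0.0296$. A larger range is known
for stabilizer codes \cite{CSS26}. These results do not bound the key rate,
which is strictly greater than $K_0$. They do control the term $G(V)$, and
we adapt one of their ideas below. The term $G(UV)$, which accounts for
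Alice's private randomization, is the one controlled by Lemma
\ref{Lem:Compare}.

For two-way post-processing, the error threshold has been found by
comparing Eve's pure states with an erasure channel, one signal at a time
\cite{Shi26}. That comparison bounds $H(A|E_fR)$ from above, whereas Lemma
\ref{Lem:Compare} bounds it from below.

\subsection{No-cloning and convexity}\label{Sec:Convex}

By (\ref{Eq:Chain}), $K\le b$ whenever
\begin{equation}\label{Eq:b}
\Delta(A|R)-\Delta(A|RU)\le b
\end{equation}
holds for all states with $U$ classical. The left side is
$I(U;B|R)-I(U;E|R)$, so we may take $b=0$ if Eve can simulate Bob's bit.
Measuring $E_q$ in the $X$ basis gives $A$ with error probability
$\frac12-\sqrt{q(1-q)}$. So when $f_0=f_1=q$, we have $b=0$ at
\begin{equation}
q_c=\tfrac12-\tfrac1{2\sqrt2}=0.14644\ldots,
\end{equation}
which is the familiar threshold of \cite{Fuchs97}.

These bounds are convex, by the flagging argument of \cite{SS08}. Suppose
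that on each signal Eve uses attack $j$ with probability $w_j$, and that
attack $j$ satisfies (\ref{Eq:b}) with $b_j$. Revealing $j$ to Bob can only
raise the key rate, and makes $\Delta$ the average of its values for the
separate attacks. Hence $K\le\sum_jw_jb_j$.

\section{Rates of Specific Protocols}

Both ends of (\ref{Eq:DeltaRange}) are attained: the lower one with trivial
$R$, and the upper one by a dual state from Lemma \ref{Lem:Dual}. To remove
$\gamma'$ from (\ref{Eq:Sandwich}) we therefore need an argument that does
not condition on an arbitrary quantum system. Let
\begin{equation}
\kappa=2\sqrt{p_{00}p_{01}}+2\sqrt{p_{10}p_{11}} .
\end{equation}

\begin{theorem}\label{Thm:Exact}
If
\begin{equation}\label{Eq:Cond}
1+\kappa\le2^{1-H(q)},
\end{equation}
then $K(\bp)=K_0+\gamma$.
\end{theorem}

We prove this after two lemmas, in which relative entropies $D$ are in
nats. Write $\EE$ for the uniform average on $\{0,1\}^n$. Let $T_\lambda$
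average a function on $\{0,1\}^n$ over independent bit flips of probability
$(1-\lambda)/2$, so that it multiplies the character $(-1)^{a\cdot j}$ by
$\lambda^{|j|}$. Let $\sigma_a$ be Eve's state given $A^n=a$, and let
$\tau={\rm diag}(p_{uv})$ be her average state for one signal.

Measuring Eve's operators in the Hilbert--Schmidt norm weighted by
$\tau^{1/4}$ on each side, which produces the constant $\kappa$, is an idea
from \cite{MF26,BLL26}. Because Alice's input is classical, we can follow
it with a comparison of geometric means, which reaches higher noise.

\begin{lemma}\label{Lem:Eve}
Let $\mu$ be a distribution of full support on $\{0,1\}^n$, and let
$\rho=\sum_a\mu(a)\sigma_a$. There is a function $r\ge0$ with
$\EE r^2\le1$ and
\begin{equation}
D(\rho\|\tau^{\ox n})\le2\sum_a\mu(a)\ln(T_{\sqrt\kappa}\,r)(a).
\end{equation}
\end{lemma}
\begin{IEEEproof}
Put $b=\rho^{1/2}$ and $c=(\tau^{\ox n})^{1/2}$, both positive definite,
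and let
\begin{equation}\nonumber
O=\int_0^\infty(c+s)^{-1}b\,(c+s)^{-1}ds .
\end{equation}
For a full-rank state $\sigma$, the Peierls--Bogoliubov inequality and
Lieb's triple matrix inequality \cite{Lieb73} give, respectively,
\begin{equation}\nonumber
e^{\Tr\sigma(\ln b-\ln c)}\le\Tr e^{\ln\sigma+\ln b-\ln c}\le\Tr\sigma O .
\end{equation}
The outer inequality holds for all states by continuity. Applying it to
each $\sigma_a$, taking logarithms and averaging, we get
\begin{equation}\nonumber
D(\rho\|\tau^{\ox n})\le2\sum_a\mu(a)\ln\Tr\sigma_aO .
\end{equation}

In the eigenbasis of $c$, the matrix $O'=c^{1/2}Oc^{1/2}$ has entries
\begin{equation}\nonumber
b_{ij}\sqrt{c_ic_j}\,\frac{\ln c_i-\ln c_j}{c_i-c_j}.
\end{equation}
The geometric mean is at most the logarithmic mean, so
$\|O'\|_2\le\|b\|_2=1$. For one signal,
\begin{equation}\nonumber
\tau^{-1/4}\sigma_a\tau^{-1/4}=\xi_0+(-1)^a\sqrt\kappa\,\xi_1,
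\end{equation}
where $\xi_0=\tau^{1/2}$ and
\begin{equation}\nonumber
\xi_1=\kappa^{-1/2}\sum_u(p_{u0}p_{u1})^{1/4}
\big(\ket{u0}\bra{u1}+\ket{u1}\bra{u0}\big)
\end{equation}
are Hermitian and orthonormal in the Hilbert--Schmidt inner product. For
$j\in\{0,1\}^n$, put $\xi_j=\xi_{j_1}\ox\cdots\ox\xi_{j_n}$, and define
$r_0(a)=\sum_j(-1)^{a\cdot j}\Tr\xi_jO'$. Then
$\Tr\sigma_aO=(T_{\sqrt\kappa}\,r_0)(a)$, and $\EE r_0^2\le1$ by Bessel's
inequality. Since $\kappa\le1$, the operator $T_{\sqrt\kappa}$ preserves
order, and we may take $r=|r_0|$.
\end{IEEEproof}

\begin{lemma}\label{Lem:Bob}
Assume (\ref{Eq:Cond}), and put $g=1-2q$. For every $r>0$ on $\{0,1\}^n$
there is $\tilde r>0$ with $\EE\tilde r^2\le\EE r^2$ and, pointwise,
\begin{equation}\label{Eq:GM}
\ln T_{\sqrt\kappa}\,r\le T_g\ln\tilde r .
\end{equation}
\end{lemma}
\begin{IEEEproof}
First let $n=1$. After scaling and relabeling,
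$T_{\sqrt\kappa}\,r=(e^\theta,e^{-\theta})$ with $\theta\ge0$. Then
\begin{equation}\nonumber
\EE r^2=\cosh^2\theta+\kappa^{-1}\sinh^2\theta .
\end{equation}
Put $y=\frac12\ln\frac{1-q}{q}$ and $\theta_0=gy/2$.

If $\theta\ge\theta_0$, take
$\tilde r=e^{\theta-\theta_0}(e^{y/2},e^{-y/2})$. Then
$T_g\ln\tilde r=(\theta,\theta-2\theta_0)$, so (\ref{Eq:GM}) holds.
Moreover,
\begin{equation}\nonumber
\EE\tilde r^2=2^{H(q)-1}e^{2\theta}
\le\frac{(\cosh\theta+\sinh\theta)^2}{1+\kappa}\le\EE r^2,
\end{equation}
by (\ref{Eq:Cond}) and the Cauchy--Schwarz inequality.

If $\theta\le\theta_0$, take $\tilde r=(e^{\theta/g},e^{-\theta/g})$, which
gives equality in (\ref{Eq:GM}). The condition $\EE\tilde r^2\le\EE r^2$
now reads
\begin{equation}\nonumber
2\sinh^2(\theta/g)\le(1+\kappa^{-1})\sinh^2\theta .
\end{equation}
It holds at $\theta_0$, where the two choices of $\tilde r$ agree. It then
holds for smaller $\theta$, because $\sinh(\theta/g)/\sinh\theta$ is
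increasing.

For general $n$, apply the one-bit case to the first coordinate, for each
value of the others. This gives $r'>0$ with $\EE r'^2\le\EE r^2$. Let
$r'_0$ and $r'_1$ be its restrictions to the two values of the first
coordinate. Averaging over flips of the other coordinates and using
H\"older's inequality, we obtain
\begin{equation}\nonumber
(T_{\sqrt\kappa}\,r)(a_1,\cdot)\le
(T_{\sqrt\kappa}\,r'_{a_1})^{1-q}\,(T_{\sqrt\kappa}\,r'_{a_1\oplus1})^{q}.
\end{equation}
The induction hypothesis for $r'_0$ and $r'_1$ finishes the proof.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{Thm:Exact}]
By (\ref{Eq:Sandwich}) and (\ref{Eq:GLower}), it suffices to show that
$G(V)\le nK_0$. Fix a value of $V$, and let $\mu$ be the conditional
distribution of $A^n$. By continuity we may assume that $\mu$ has full
support. Let $\mu_B$ be the distribution of $B^n$, let $\rho$ be Eve's
state, and let $\pi$ be the uniform distribution.

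Given $A^n$, both $B^n$ and $E^n$ have entropy $nH(q)$. So this value of
$V$ contributes $H(\mu_B)-S(\rho)$ to $G(V)$. Every $\sigma_a$ has diagonal
$\tau^{\ox n}$, and therefore
\begin{equation}\nonumber
H(\mu_B)-S(\rho)=nK_0+
\frac{D(\rho\|\tau^{\ox n})-D(\mu_B\|\pi)}{\ln2}.
\end{equation}
Take $r$ from Lemma \ref{Lem:Eve}, and apply Lemma \ref{Lem:Bob} to
$r+\epsilon$. This gives
\begin{align}
D(\rho\|\tau^{\ox n})&\le\sum_b\mu_B(b)\ln\tilde r(b)^2\nonumber\\
&\le D(\mu_B\|\pi)+\ln\EE\tilde r^2,\nonumber
\end{align}
where the second step is Jensen's inequality. The last term is at most
$2\ln(1+\epsilon)$, and we let $\epsilon\to0$.
\end{IEEEproof}

\subsection{The Six-State Protocol}

Here the observed error rates determine the Pauli attack:
$p_{00}=1-3q/2$, and the other three probabilities are $q/2$. Thus
$f_0=q/(2-2q)$, $f_1=1/2$ and $\kappa=q+\sqrt{2q-3q^2}$.

\begin{corollary}\label{Cor:Six}
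For $0<q\le0.088$,
\begin{align}
K_6(q)=\max_t\Big[&1-H(q+t-2qt)+q\big(H(t)-1\big)\nonumber\\
&+(1-q)\,\psi\big(4f_0(1-f_0)t(1-t)\big)\nonumber\\
&-(1-q)H(f_0)\Big].\nonumber
\end{align}
\end{corollary}
\begin{IEEEproof}
The right side is $K_0+\gamma$, which is achievable against general attacks
\cite{RGK05}. The depolarizing attack treats all three bases alike, so
$K_6(q)\le K(\bp)$. In this range the left side of (\ref{Eq:Cond})
increases with $q$ and the right side decreases. At $q=0.088$ the left side
is below $1.480$ and the right side is above $1.484$, so Theorem
\ref{Thm:Exact} applies.
\end{IEEEproof}

\subsection{The BB84 Protocol}

Let Eve apply bit and phase errors independently, each with probability
$q$. This attack treats the two bases alike. It has $f_0=f_1=q$ and
$K_0=1-2H(q)$, and both $\gamma$ and $\gamma'$ equal the function
$\gamma(q)$ of (\ref{Eq:gamma}). Let $q_0\approx0.0758$ be the root in
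$(0,\frac12)$ of
\begin{equation}\label{Eq:q0}
1+2\sqrt{q(1-q)}=2^{1-H(q)} .
\end{equation}
At $q=0.075$ the left side is below $1.527$ and the right side is above
$1.532$, so $q_0>0.075$.

\begin{theorem}\label{Thm:BB84}
For $0<q\le q_0$,
\begin{equation}
\KBB(q)=1-2H(q)+\gamma(q).
\end{equation}
For all $0<q<\frac12$,
\begin{equation}\label{Eq:Two}
\KBB(q)\le1-2H(q)+2\gamma(q).
\end{equation}
On $(0,q_c]$, $\KBB$ is also bounded by the largest convex function that
lies below the right side of (\ref{Eq:Two}) and vanishes at $q_c$.
\end{theorem}
\begin{IEEEproof}
The upper bounds are Theorem \ref{Thm:Exact}, Theorem \ref{Thm:Main} and
the argument of Section \ref{Sec:Convex}, applied to this attack and to
mixtures of such attacks.

For the lower bound, it is shown in \cite{RGK05} that the rate
$I(U;B)-I(U;E)$ with bitwise noise, minimized over Pauli attacks with the
observed error rates, is achievable against general attacks. Independent
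errors attain the minimum (see also \cite{Woodhead14}). Indeed, if
$\sum_up_uf_u=q$, Eve's two states have purifications
$\sum_u\sqrt{p_u}\ket u\ket u\ket{e^{f_u}_a}$ with overlap $1-2q$, so they
can be prepared from $E_q$.
\end{IEEEproof}

\begin{corollary}\label{Cor:Explicit}
For $0<q<\frac12$,
\begin{equation}\label{Eq:GammaBound}
0<\gamma(q)\le(\log_2e)\,2^{-(1-H(q))/q}.
\end{equation}
For $0.11\le q\le q_c$,
\begin{equation}\label{Eq:Line}
\KBB(q)\le1.85\,(q_c-q).
\end{equation}
\end{corollary}
\begin{IEEEproof}
Put $c=4q(1-q)$ and $y=t(1-t)\in[0,\frac14]$. Then
$\gamma(q)=\max_y[\psi(cy)-\phi(y)]$, where
\begin{equation}\nonumber
\phi(y)=\psi\big(c/4+(1-c)y\big)-H(q).
\end{equation}
For $w=z(1-z)$ with $z<\frac12$, we have
$\psi'(w)=(1-2z)^{-1}\log_2\frac{1-z}{z}$. This decreases in $w$ and
diverges at $0$. Hence $\psi$ and $\phi$ are concave, and $\gamma(q)>0$.

Write $cy=z(1-z)$ with $z\le q$. Concavity gives
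\begin{equation}\nonumber
\phi(y)\ge4y(1-H(q))\ge z(1-H(q))/q,
\end{equation}
while $\psi(cy)=H(z)\le z\log_2(e/z)$. Maximizing the difference of these
bounds over $z$ proves (\ref{Eq:GammaBound}).

Now let $q=0.11$. The tangents to $\psi$ at $z=0.025$ and $z=0.05$ give
\begin{equation}\nonumber
\psi(cy)\le\min(0.0331+2.179y,\ 0.0623+1.849y).
\end{equation}
Use the first line on $[0,0.09]$ and the second on $[0.09,0.25]$. A line
minus $\phi$ is convex, so we need only check the endpoints. There
$\phi(0)=0$, $\phi(0.09)=H(0.188)-H(0.11)>0.197$ and $\phi(0.25)>0.5$.
Hence $\gamma(0.11)\le0.0331$. As $1-2H(0.11)<0.0002$, the right side of
(\ref{Eq:Two}) is below $0.067$, and convexity gives (\ref{Eq:Line}).
\end{IEEEproof}

For comparison, $H'$ is convex on $(0,\frac12)$, so the right side of
(\ref{Eq:SS}) is at least
\begin{equation}\nonumber
2(\log_23)\big(\tfrac14-2q(1-q)\big)\ge4.48\,(q_c-q)
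\end{equation}
for $q\le q_c$. At $q=0.075$ this line is above $0.32$, while
(\ref{Eq:Two}) and (\ref{Eq:GammaBound}) give less than $0.242$. By
convexity, our bound is at most $0.76$ times (\ref{Eq:SS}) on
$[0.075,q_c]$, and at most $0.42$ times it on $[0.11,q_c]$. At $q=0.11$ it
lowers the upper bound from $0.173$ to $0.067$. We have not evaluated the
bounds of \cite{SSWR17,Wang21,KFG22} above $q_0$.

The exact rate above $q_0$ remains open. Some restriction on $q$ is
necessary, since bitwise noise yields no key beyond about $12.4\%$, whereas
adding repetition codes yields key up to $12.9\%$ \cite{SRS08}.

\section{Key Rates and Symmetric Assistance}\label{Sec:Sym}

A degradable extension also bounds the private capacity in the presence of
a symmetric side channel \cite{S08}. This keeps it polynomially far from
the key rate. Let $\cN_q$ be the channel with independent bit and phase
errors of probability $q$. We claim that, for all sufficiently small $q$,
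every degradable extension $\cT$ of $\cN_q$ has
\begin{equation}\label{Eq:Barrier}
Q^{(1)}(\cT)\ge1-2H(q)+q^3 .
\end{equation}

Let $\cA$ be a $50\%$ erasure channel. It is degradable,
self-complementary and of zero capacity. Hence
$C_p(\cN_q\ox\cA)\le Q^{(1)}(\cT)$, by additivity for degradable channels
\cite{DS05,S08}. For any input $\rho$ to $\cN_q\ox\cA$, the conjugates of
$\rho$ by products of Pauli and Weyl operators average to the maximally
mixed state, and all have the same coherent information $I^c$. This
ensemble shows that
\begin{equation}\nonumber
C_p(\cN_q\ox\cA)\ge1-2H(q)-I^c(\cN_q\ox\cA,\rho).
\end{equation}
Now apply the identity of Smith and Yard \cite{SY08} to the complement of
$\cN_q$. It states that for any finite ensemble of inputs to $\cN_q$,
labeled by $U$, and for $\cA$ of large enough dimension, some $\rho$ has
\begin{equation}\nonumber
-I^c(\cN_q\ox\cA,\rho)=\tfrac12\left[I(U;E)-I(U;B)\right].
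\end{equation}
Take two equally likely diagonal inputs, with $\Pr(A=1)$ equal to $0$ and
$2t$, where $t=q^2$. With $c=4q(1-q)$,
\begin{align}
I(U;E)&=\psi(ct(1-t))-\tfrac12\psi(2ct(1-2t))\nonumber\\
&=(4+o(1))\,q^3,\nonumber
\end{align}
while a second-order expansion of $H$ about $q$ gives
$I(U;B)=(\frac12\log_2e+o(1))\,q^3$. This proves (\ref{Eq:Barrier}). By
contrast, $\KBB(q)$ exceeds $1-2H(q)$ by an amount exponentially small in
$1/q$.

Our bounds use the fact that Alice's raw data are classical, and they do
not apply to the private capacity itself. The two quantities can differ.
The rate in Corollary \ref{Cor:Six} is the private information of an
ensemble for one use of the depolarizing channel. At sufficiently low
noise, the private capacity of that channel strictly exceeds its one-use
private information \cite[Prop.~4]{BLL26}. It is therefore strictly larger
than the one-way key rate of the six-state protocol.

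\end{document}
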